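\documentclass[11pt,onecolumn]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}^{d-1}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Sharp Rates of Convergence to Equilibrium\\
for the Boltzmann Equation with Soft Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the rate of convergence to equilibrium for the spatially homogeneous Boltzmann equation with soft potentials, $-4<\gamma<0$, without angular cutoff. Every weak solution with finite mass, energy and entropy that obeys the $H$ theorem converges to its Maxwellian in relative entropy. If the initial datum has a moment of order $k>2$, the rate is $t^{-(k-2)/|\gamma|}$, and this exponent is optimal. More precisely, for regularly decaying tails the relative entropy at time $t$ is comparable to the energy initially carried by speeds above $t^{1/|\gamma|}$. We assume no smoothness, no pointwise lower bound and no closeness to equilibrium. The main ingredient is a stability estimate for Maxwellians, which we prove using Brenier maps.
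\end{abstract}

\section{Introduction}

Let $d\geq2$. The velocity density $f_t$ of a spatially homogeneous dilute gas evolves according to the Boltzmann equation
\begin{equation}\label{BE}
\partial_t f=\int_{\R^d}\int_{\Sp}B(|z|,\theta)\,(f'f'_*-ff_*)\,d\sigma\,dv_*,\qquad z=v-v_* .
\end{equation}
Here $\theta$ is the angle between $z$ and $\sigma$, and $f,f_*,f',f'_*$ are the values of $f$ at $v$, $v_*$ and
\[
v'=\tfrac12(v+v_*)+\tfrac12|z|\sigma,\qquad v'_*=\tfrac12(v+v_*)-\tfrac12|z|\sigma .
\]
We call a probability density \emph{normalized} if $\int fv=0$ and $\int f|v|^2=d$. This property is conserved, and the corresponding equilibrium is the standard Gaussian density $M$. Boltzmann's $H$ theorem says that the relative entropy $H(f):=\int f\log(f/M)$ decreases at the rate
\[
D(f):=\frac14\int B\,(ff_*-f'f'_*)\log\frac{ff_*}{f'f'_*}\,d\sigma\,dv_*\,dv .
\]

The kernel $B$ typically behaves like $|z|^\gamma$. For hard potentials ($\gamma>0$) fast particles collide often, and convergence to $M$ is exponential \cite{Mou}. For soft potentials ($\gamma<0$) a particle of speed $r$ keeps its energy for a time of order $r^{|\gamma|}$. Carlen, Carvalho and Lu \cite{CCL} showed that, for this reason, the energy tail of $f_0$ bounds the speed of convergence from below. Their upper bounds require further hypotheses and do not match the lower bound. This leaves the following question: \emph{does a solution with only finite mass, energy and entropy converge to equilibrium, and is the initial energy tail the only thing that slows it down?}

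We answer both parts affirmatively for kernels without angular cutoff, a class that includes all soft inverse power laws. The proof adapts the transport argument by which Courtade, Fathi and Pananjady \cite{CFP} established stability of the entropy power inequality. A collision is an orthogonal transformation of a pair of velocities, and it takes the place of the rotation in their argument.

We now fix the setting. Write $\kappa=|\gamma|$ and $\br v=(1+|v|^2)^{1/2}$. After the usual symmetrization in $\sigma$, the kernel vanishes for $\theta>\pi/2$. We assume that for some $\kappa\in(0,4)$, $\nu\in(0,2)$ and $c_0,C_0>0$,
\begin{gather}
\int_{\Sp}B\,\theta^2\,d\sigma\leq C_0|z|^{-\kappa},\label{B1}\\
B\geq B_-:=c_0\br z^{-\kappa}\,\theta^{1-d-\nu}\,\mathbf 1\big\{\tfrac\pi4\br z^{-\kappa/\nu}\leq\theta\leq\tfrac\pi2\big\}.\label{B2}
\end{gather}
Both conditions hold if $B\asymp|z|^{-\kappa}\theta^{1-d-\nu}$. In particular, they hold in $\R^3$ for a repulsive force $r^{-s}$ with $2<s<5$, where $\kappa=\frac{5-s}{s-1}$ and $\nu=\frac2{s-1}$. For a function $\zeta$, put $\Delta\zeta=\zeta'+\zeta'_*-\zeta-\zeta_*$. The following notion of solution goes back to Villani \cite{Vil98}; see also \cite{CCL}.

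\begin{definition}
A \emph{weak solution} of \eqref{BE} is a family $(f_t)_{t\geq0}$ of normalized densities with $H(f_0)<\infty$ such that
\begin{equation}\label{weak}
\int (f_t-f_0)\,\zeta=\frac14\int_0^t\!\!\int B\,(ff_*-f'f'_*)\,\Delta\zeta
\end{equation}
for all $t$ and all $\zeta\in C^2_b(\R^d)$, and such that
\begin{equation}\label{Hthm}
H(f_t)+\int_s^tD(f_\tau)\,d\tau\leq H(f_s)\qquad\text{for all }t\geq s
\end{equation}
holds with $s=0$. The solution is \emph{dissipative} if \eqref{Hthm} also holds for almost every $s>0$.
\end{definition}

Throughout, $H_0$ is an upper bound for the entropy. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $d$, $H_0$, the constants in \eqref{B1}--\eqref{B2}, and the fixed exponents in the statement at hand.

\subsection*{Organization}
Section \ref{sec:main} states the results, compares them with earlier work, and shows that the rate cannot be improved. Section \ref{sec:proofs} explains the transport argument and contains the proofs. Section \ref{sec:ext} treats arbitrary initial data and kernels with cutoff. Three facts about Gaussians and spheres are proved in the Appendix.

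\section{Main Results}\label{sec:main}

\subsection{Convergence to equilibrium}

For an integer $N\geq1$ and $t\geq1$, define
\[
\mathcal I_N(t):=\int f_0(v)\,|v|^2\min\big\{1,\,|v|^\kappa/t\big\}^N\,dv .
\]
This is the initial energy above the speed $t^{1/\kappa}$, with a soft threshold. Since $\int_{|v|\geq1}f_0|v|^2\geq d-1$, we always have $\mathcal I_N(t)\geq t^{-N}$.

\begin{theorem}\label{thm:main}
Let $(f_t)$ be a dissipative solution with $H(f_0)\leq H_0$. Then, for every $N\geq1$,
\begin{equation}\label{rate}
H(f_t)\leq C\,\mathcal I_N(t)\qquad\text{for all }t\geq1 .
\end{equation}
\end{theorem}

Dominated convergence, with $N>(k-2)/\kappa$, gives the following.

\begin{corollary}\label{cor:moments}
Every dissipative solution satisfies $H(f_t)\to0$, and hence $f_t\to M$ in $L^1$. If $\int f_0|v|^k<\infty$ for some $k>2$, then $H(f_t)=o(t^{-(k-2)/\kappa})$.
\end{corollary}

\begin{remark}
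Dissipativity only asks that the $H$ theorem may be restarted at later times. We do not know whether every weak solution has this property. However, every normalized $f_0$ of finite entropy gives rise to a weak solution that satisfies \eqref{rate}; see Proposition \ref{prop:exist}.
\end{remark}

Theorem \ref{thm:main} rests on an inequality between entropy and entropy production. It is linear in $D(f)$, and its only error terms are the energy tail and an exponentially small remainder.

\begin{theorem}\label{thm:static}
If $f$ is normalized and $H(f)\leq H_0$, then for all $R\geq1$,
\[
H(f)\leq C\Big(R^{\kappa+2}D(f)+\int_{|v|>R}f|v|^2+e^{-cR^2}\Big).
\]
\end{theorem}

This in turn comes from a stability estimate for the fact that only Maxwellians are invariant under collisions. For $F\in L^2(\R^d\times\R^d)$, let $\Pi F(v,v_*)$ be the average of $F(v',v'_*)$ over $\sigma\in\Sp$. Then $\Pi$ is the orthogonal projection onto functions of $v+v_*$ and $|z|$. Let $M_{u,T}$ be the Gaussian density with mean $u$ and covariance $T\,\I$. Norms and inner products without subscripts are those of $L^2$.

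\begin{theorem}\label{thm:stab}
Let $\varphi\geq0$ satisfy $\|\varphi\|=1$, and suppose that $\alpha:=\max_{u,T}\br{\varphi,\sqrt{M_{u,T}}}\geq\alpha_0>0$. Then
\[
1-\alpha^2\leq C\,\|\varphi\otimes\varphi-\Pi(\varphi\otimes\varphi)\|^2,
\]
where $C$ depends only on $d$ and $\alpha_0$.
\end{theorem}

The left side is the squared distance from $\varphi$ to the multiples of the functions $\sqrt{M_{u,T}}$. The maximum is attained because these functions tend weakly to zero as $(u,T)$ leaves compact subsets of $\R^d\times(0,\infty)$.

\subsection{Relation to prior work}

The closest result is that of Carlen, Carvalho and Lu \cite{CCL}. For $-4\leq\gamma<0$, with or without cutoff, they proved $L^1$ convergence in time average when $f_0$ has finite entropy and a moment of order greater than $2+|\gamma|$. For cutoff kernels with $\gamma\geq-1$ they obtained algebraic upper and lower bounds on the rate. Theorem \ref{thm:main} needs neither the extra moment nor the time average, measures convergence in relative entropy, and gives the exact rate. To our knowledge, even the first assertion of Corollary \ref{cor:moments} is new. Proposition \ref{prop:cutoff} removes the extra moment for cutoff kernels as well.

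Faster rates are known under stronger hypotheses. Toscani and Villani \cite{TV} and Desvillettes and Mouhot \cite{DM} obtained algebraic rates of high order for regularized kernels and data with additional regularity and decay. These works use almost linear entropy inequalities \cite{Vil03}, whose constants depend on high moments, smoothness and pointwise lower bounds. Near equilibrium, stretched exponential decay goes back to Caflisch \cite{Cafl} and Strain and Guo \cite{SG}. Cao, He and Ji \cite{CHJ} found sharp algebraic rates without cutoff, for small perturbations in Sobolev spaces with high polynomial weights. For the Landau equation with Coulomb interaction, see \cite{CDH}. Our results do not recover stretched exponential rates: for rapidly decaying data, Theorem \ref{thm:main} gives $O(t^{-N})$ for every $N$.

Finally, Theorem \ref{thm:static} is related to Cercignani's conjecture $D\geq\lambda H$. The conjecture is false in general \cite{BC} and true for super-quadratic kernels \cite{Vil03}; see the survey \cite{DMV} and the recent preprint \cite{Strong}. Such an inequality would force exponential decay, so by the next proposition it cannot hold along the solutions considered here.

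\subsection{Slow convergence: an example}

Let $\mathcal E(r):=\int_{|v|>r}f_0|v|^2$. Theorem \ref{thm:main} is exact for every initial datum whose energy tail decays regularly. The lower bound below is a version, in relative entropy, of the phenomenon found in \cite{CCL}.

\begin{proposition}\label{prop:lower}
Suppose that $\mathcal E(r)\leq\Lambda_0\,\mathcal E(2r)$ for some $\Lambda_0$ and all $r\geq1$. Then every dissipative solution satisfies
\[
c\,\mathcal E(t^{1/\kappa})\leq H(f_t)\leq C\,\mathcal E(t^{1/\kappa})
\]
for all large $t$, where $c$ and $C$ also depend on $\Lambda_0$. The lower bound holds for all weak solutions.
\end{proposition}

For example, if $f_0\asymp|v|^{-d-2}(\log|v|)^{-2}$ at infinity, then $H(f_t)\asymp1/\log t$. If $f_0\asymp|v|^{-d-k}(\log|v|)^{-2}$ with $k>2$, then $f_0$ has a moment of order $k$ and $H(f_t)\asymp t^{-(k-2)/\kappa}(\log t)^{-2}$. The exponent in Corollary \ref{cor:moments} is therefore optimal.

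\section{Discussion and Proofs}\label{sec:proofs}

Rioul \cite{Rioul} proved the entropy power inequality by writing two independent vectors as images of Gaussian vectors, rotating the Gaussian pair, and conditioning on one component. Courtade, Fathi and Pananjady \cite{CFP} made this quantitative in three steps. They took the maps to be Brenier maps, combined Caffarelli's contraction theorem with strong concavity of $\log\det$ to bound the Jacobians in mean square, and concluded with the Gaussian Poincar\'e inequality.

We follow the same plan with the rotation replaced by a collision. For $\omega\in\Sp$, let $P=\omega\otimes\omega$ and
\[
\mathcal C_\omega(v,v_*)=\big((\I-P)v+Pv_*,\;Pv+(\I-P)v_*\big).
\]
This map is an orthogonal involution, and it preserves $v+v_*$ and $|z|$. Two things change relative to \cite{CFP}. First, our densities are not log-concave, so we smooth them and apply Caffarelli's theorem to the map going \emph{to} the Gaussian. Second, a collision only detects the traceless part of the Jacobian, so we need an inequality of Korn type.

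For a matrix $J$, write $J^\circ=J-\frac{\tr J}d\I$, and let $|J|$ be the Frobenius norm. Let $d\omega$ be the uniform probability measure on $\Sp$.

\begin{lemma}\label{lem:transport}
Let $g$ be the density of $X=Y+G$, where $\EE|Y|^2<\infty$ and $G\sim M$ is independent of $Y$. Let $g_\omega$ be the density of $X'=(\I-P)X+PX_*$, where $X_*$ is an independent copy of $X$. The Brenier map $S$ from $g$ to $M$ satisfies $0<\nabla S\leq\I$ and
\[
\int|(\nabla S)^\circ|^2\,g\leq(d+2)\int_{\Sp}\Big(\int g\log\frac g{g_\omega}\Big)\,d\omega .
\]
\end{lemma}

\begin{proof}
Both $g$ and $M$ are smooth and positive on $\R^d$, so $S$ is a smooth diffeomorphism with symmetric positive definite Jacobian \cite{Caf92,CF}. Moreover, $-\nabla^2\log g(x)=\I-\operatorname{Cov}(Y\mid X=x)\leq\I$. Caffarelli's theorem \cite{Caf00}, in the form given in \cite{CP}, states that the Brenier map from $e^{-V}$ to $e^{-W}$ is $1$-Lipschitz whenever $\nabla^2V\leq\I\leq\nabla^2W$. Hence $\nabla S\leq\I$.

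Let $h$ denote differential entropy. Since $g_\omega$ is the product of the marginals of $g$ on $\R\omega$ and $\omega^\perp$, we have $\int g\log(g/g_\omega)=h(X')-h(X)$. Put $U=S(X)$, $U_*=S(X_*)$ and $(U',U'_*)=\mathcal C_\omega(U,U_*)$. Then $U'$ and $U'_*$ are again independent standard Gaussian vectors. Let $A=\nabla S^{-1}(U)$ and $A_*=\nabla S^{-1}(U_*)$. For fixed $U'_*$, the map $U'\mapsto X'$ has the positive definite Jacobian $(\I-P)A(\I-P)+PA_*P$, so it is injective. Therefore
\[
h(X')\geq h(X'\mid U'_*)=h(M)+\EE\log\det(A|_{\omega^\perp})+\EE\log(\omega\cdot A_*\omega),
\]
where $A|_{\omega^\perp}$ is the compression of $A$ to $\omega^\perp$. Also $h(X)=h(M)+\EE\log\det A$. All these expectations are finite, because $A\geq\I$ and $h(X)<\infty$. Since $A_*$ has the law of $A$ and $\det(A|_{\omega^\perp})=(\omega\cdot A^{-1}\omega)\det A$, we obtain
\[
h(X')-h(X)\geq\EE\log\big[(\omega\cdot J\omega)(\omega\cdot J^{-1}\omega)\big],\qquad J=\nabla S(X).
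\]
Let $a=\omega\cdot J\omega$, $b=(\I-P)J\omega$ and $J_\perp=J|_{\omega^\perp}$. By the Schur complement formula and $J\leq\I$, the logarithm equals
\[
-\log\big(1-a^{-1}\,b\cdot J_\perp^{-1}b\big)\geq|b|^2 .
\]
This is the strong concavity estimate of \cite{CFP}, applied to $J$ and its reflection in $\omega^\perp$. Finally,
\[
\int|b|^2\,d\omega=\frac{\tr J^2}d-\frac{2\tr J^2+(\tr J)^2}{d(d+2)}=\frac{|J^\circ|^2}{d+2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:stab}}

Lemma \ref{lem:transport} will control the low Hermite modes of $\varphi$. The high modes are controlled by the compactness of the gain operator, a classical idea \cite{Grad}. We expand around the nearest Gaussian, as in \cite{BE}.

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Constants in this proof depend only on $d$ and $\alpha_0$. Put $F=\varphi\otimes\varphi$ and $\delta=\|F-\Pi F\|^2$. We may assume that $\delta$ is small, since $1-\alpha^2\leq1$. Both $\alpha$ and $\delta$ are invariant under unitary translations and dilations of $\varphi$, so we may also assume that the maximum is attained at $m:=\sqrt M$. Write $\varphi=\alpha m+\psi$. Then $\|\psi\|^2=1-\alpha^2$, and the first-order conditions at the maximum give
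\begin{equation}\label{orth}
\psi\perp m,\ v_1m,\ \dots,\ v_dm,\ |v|^2m .
\end{equation}

\emph{Step 1: Smoothing.} Define
\[
\mathcal T\xi(x)=\int\xi(v)\,e^{-|v|^2/6}M(x-v/2)\,dv,\qquad Z=\int\varphi\,e^{-|v|^2/6},\qquad g=\mathcal T\varphi/Z .
\]
Since $\varphi\geq0$ and $\br{\varphi,m}\geq\alpha_0$, we have $c\leq Z\leq C$. The function $g$ is the density of $V/2+G$, where $V$ has density $\varphi e^{-|v|^2/6}/Z$, and $\EE|V|^2\leq C$. Likewise $g_\omega$ is the density of $V'/2+G$, where $(V',V'_*)=\mathcal C_\omega(V,V_*)$ and $\EE|V'|^2=\EE|V|^2$. By Jensen's inequality,
\begin{equation}\label{glow}
\min\{g(x),g_\omega(x)\}\geq c\,e^{-5|x|^2/9}.
\end{equation}
On the other hand,
\[
g(x)-g_\omega(x)=Z^{-2}\iint(F-F\circ\mathcal C_\omega)\,e^{-(|v|^2+|v_*|^2)/6}M(x-v/2)\,dv\,dv_* .
\]
Since $\Pi F$ is invariant under $\mathcal C_\omega$, we have $\|F-F\circ\mathcal C_\omega\|\leq2\sqrt\delta$. The Cauchy--Schwarz inequality then gives $(g-g_\omega)^2\leq C\delta e^{-4|x|^2/7}$. As $4/7>5/9$,
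\[
\int g\log\frac g{g_\omega}\leq\int\frac{(g-g_\omega)^2}{g_\omega}\leq C\delta .
\]

\emph{Step 2: Transport.} Let $\|\cdot\|_w$ be the norm of $L^2(e^{-|x|^2}dx)$. By Lemma \ref{lem:transport} and \eqref{glow}, $\|(\nabla S)^\circ\|_w\leq C\sqrt\delta$. By Lemma \ref{lem:korn} and the Gaussian Poincar\'e inequality, there are $\lambda\in(0,1]$ and $b\in\R^d$ with
\[
\|\nabla S-\lambda\I\|_w+\|S-\lambda x-b\|_w\leq C\sqrt\delta .
\]
Now $g=M(S)\det\nabla S$. The function $M$ is bounded and Lipschitz, and so is $\det$ on $\{0\leq J\leq\I\}$. Hence
\begin{equation}\label{gGamma}
\|g-\Gamma\|_w\leq C\sqrt\delta,\qquad\Gamma(x):=\lambda^dM(\lambda x+b).
\end{equation}

\emph{Step 3: Low modes.} Completing the square shows that, for every polynomial $p$,
\begin{equation}\label{dual}
\int\mathcal T\psi\;p\;e^{-|x|^2}dx=c_d\int\psi\,m\,\tilde p\,dv,\qquad\tilde p(v):=\EE\,p\big(v/6+G/\sqrt3\big),
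\end{equation}
with $c_d>0$. The map $p\mapsto\tilde p$ is a bijection on polynomials, and it preserves the span of $1,x_1,\dots,x_d,|x|^2$.

Let $\Gamma_0=\alpha\mathcal Tm/Z$. This is a fixed isotropic Gaussian multiplied by a factor in $[c,C]$, and $g-\Gamma_0=\mathcal T\psi/Z$. By \eqref{orth}, \eqref{gGamma} and \eqref{dual}, the mass, momentum and energy of $\Gamma e^{-|x|^2}$ and $\Gamma_0e^{-|x|^2}$ differ by at most $C\sqrt\delta$. Both functions have the form $\exp(a_0+a_1\cdot x-a_2|x|^2)$, and the coefficients are smooth functions of those moments. As $\delta$ is small, the coefficients differ by at most $C\sqrt\delta$, and so $\|\Gamma-\Gamma_0\|_w\leq C\sqrt\delta$. Together with \eqref{gGamma}, this gives $\|\mathcal T\psi\|_w\leq C\sqrt\delta$.

Let $\psi_k$ be the orthogonal projection of $\psi$ onto $\{pm:\deg p\leq k\}$. By \eqref{dual},
\begin{equation}\label{low}
\|\psi_k\|\leq C_k\sqrt\delta\qquad\text{for every }k .
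\end{equation}

\emph{Step 4: High modes.} Put $F_1=\alpha\,m\otimes\psi+\psi\otimes\varphi$, so that $F=\alpha^2m\otimes m+F_1$ and $F-\Pi F=F_1-\Pi F_1$. We have $\|F_1\|\leq2\|\psi\|$ and $\br{F_1,\psi\otimes m}=\alpha\|\psi\|^2$. Pairing $F-\Pi F$ with $\psi\otimes m$ gives
\[
\alpha\|\psi\|\leq\sqrt\delta+2\|\Pi(\psi\otimes m)\| .
\]
By Lemma \ref{lem:compact}, there is $k=k(d,\alpha_0)$ such that $\|\Pi(\psi\otimes m)\|\leq\frac{\alpha_0}4\|\psi\|+\|\psi_k\|$. With \eqref{low}, we conclude that $\|\psi\|\leq C\sqrt\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:static}}

We use two standard facts. The first is
\begin{equation}\label{hell}
D(f)\geq\int B\,\big(\sqrt{ff_*}-\sqrt{f'f'_*}\big)^2 .
\end{equation}
The second is that, for every measurable set $\Omega$ with $0<\int_\Omega M<1$,
\begin{equation}\label{ui}
\int_\Omega f\leq\frac{H(f)+\log2}{\log(1/\int_\Omega M)} .
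\end{equation}
In this subsection $f$ is normalized and $H(f)\leq H_0$.

\begin{lemma}\label{lem:bulk}
There is a constant $R_0$ with the following property. For each $R\geq R_0$ there is $\widetilde M=\varrho M_{u,T}$, with $\varrho,T\in[c,C]$ and $|u|\leq C$, such that
\[
\int_{|v|\leq R}\big(\sqrt f-\sqrt{\widetilde M}\big)^2\leq CR^\kappa D(f).
\]
\end{lemma}

\begin{proof}
Let $\varphi=\beta^{-1}\sqrt f\,e^{-|v|^2/R^2}$, with $\beta$ chosen so that $\|\varphi\|=1$. By Jensen's inequality, $c\leq\beta\leq1$ and $\br{\varphi,m}\geq\exp(-H_0/2-d/R^2)\geq c$. The weight $e^{-2(|v|^2+|v_*|^2)/R^2}$ is invariant under collisions, and it is at most $e^{-|z|^2/R^2}\leq CR^\kappa\br z^{-\kappa}$. Apply Lemma \ref{lem:sphere} on each sphere on which $v+v_*$ and $|z|$ are fixed. With \eqref{B2} and \eqref{hell}, this gives
\[
\|\varphi\otimes\varphi-\Pi(\varphi\otimes\varphi)\|^2\leq CR^\kappa\int_{\pi/4\leq\theta\leq\pi/2}\br z^{-\kappa}\big(\sqrt{ff_*}-\sqrt{f'f'_*}\big)^2\leq CR^\kappa D(f).
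\]
By Theorem \ref{thm:stab}, there is $\mu=\sqrt{M_{u_1,T_1}}$ with $\alpha=\br{\varphi,\mu}\geq c$ and $\|\varphi-\alpha\mu\|^2\leq CR^\kappa D(f)$.

It remains to bound the parameters. Let $\Omega=\{\mu>m\}$ and
\[
\xi=\br{m,\mu}=\Big(\frac{2\sqrt{T_1}}{1+T_1}\Big)^{d/2}\exp\Big(-\frac{|u_1|^2}{4(1+T_1)}\Big).
\]
Then $\int_\Omega M\leq\xi$ and $\int_{\Omega^c}\mu^2\leq\xi$. Hence $c\leq\br{\sqrt f,\mu}\leq(\int_\Omega f)^{1/2}+\xi^{1/2}$, and \eqref{ui} forces $\xi\geq c$. Thus $T_1\in[c,C]$ and $|u_1|\leq C$. For $R_0$ large, $\widetilde M=(\alpha\beta\mu)^2e^{2|v|^2/R^2}$ has the required properties.
\end{proof}

The next lemma controls high peaks of $f$. It is the only place where small angles are used.

\begin{lemma}\label{lem:peaks}
There are constants $K_0\geq e$ and $q_0\geq0$ such that, with $K(v)=K_0\br v^{q_0}$,
\[
\int_{f>K}f\log f\leq CD(f).
\]
\end{lemma}

\begin{proof}
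The ball $\{|v|^2\leq2d\}$ has $f$-mass at least $1/2$. For a small constant $c_1$, its subset $\mathcal G$ on which $f\geq c_1$ therefore has $f$-mass at least $1/4$. By \eqref{ui}, $\mathcal G$ has Lebesgue measure at least $c$.

Fix $v$ with $f(v)>K(v)$, and consider the measure $B_-\,d\sigma\,dv_*$ on $\mathcal G\times\Sp$. Since $\int B_-\,d\sigma\geq c$ for every $z$, its total mass is at least a constant $c_2>0$. On its support, $B_-$ and $1/\theta$ are bounded by $C$ times a fixed power of $\br v$.

For fixed $\sigma$, the map $v_*\mapsto v'$ is injective on $\{\theta\neq0\}$. Indeed, $y=2(v'-v)=|z|\sigma-z$ determines $|z|=|y|^2/(2\sigma\cdot y)$, and hence $z$. Its Jacobian is $2^{-d}(1-\cos\theta)$. In the same way, $v_*\mapsto v'_*$ is injective with Jacobian $2^{-d}(1+\cos\theta)$. The set $\{f>f(v)^{1/4}\}$ has Lebesgue measure at most $f(v)^{-1/4}$. So the collisions with $\max\{f',f'_*\}>f(v)^{1/4}$ have total mass at most $C\br v^{q_1}f(v)^{-1/4}$, for some $q_1=q_1(d,\kappa,\nu)$. This is at most $c_2/2$ if $q_0=4q_1$ and $K_0$ is large.

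For the remaining collisions, $ff_*\geq c_1f(v)$ and $f'f'_*\leq f(v)^{1/2}$. If $K_0$ is large, the integrand $(ff_*-f'f'_*)\log(ff_*/f'f'_*)$ is then at least $cf(v)\log f(v)$. Integrating over $v$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:static}]
For $R<R_0$ the claim follows from $H(f)\leq H_0$. Otherwise, take $\widetilde M$ from Lemma \ref{lem:bulk}, and let $\Phi(a,b)=a\log(a/b)-a+b\geq0$. Since $\log(M/\widetilde M)$ is a combination of $1$, $v$ and $|v|^2$,
\[
\int\Phi(f,\widetilde M)=H(f)+\int\Phi(M,\widetilde M)\geq H(f).
\]
We have $\log(1/\widetilde M)\leq C\br v^2$ and $\widetilde M\leq Ce^{-c|v|^2}$. We also have the elementary bound $\Phi(a,b)\leq C(\sqrt a-\sqrt b)^2(1+\log_+(a/b))$. Treating the cases $f\leq K$ and $f>K$ separately, we find
\[
\Phi(f,\widetilde M)\leq
\begin{cases}
CR^2\big(\sqrt f-\sqrt{\widetilde M}\big)^2+CR^2\,\mathbf 1_{f>K}\,f\log f,&|v|\leq R,\\[2pt]
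\mathbf 1_{f>K}\,f\log f+Cf|v|^2+\widetilde M,&|v|>R .
\end{cases}
\]
Now integrate, and apply Lemmas \ref{lem:bulk} and \ref{lem:peaks}.
\end{proof}

\subsection{Decay of the energy tail}

The estimates in this subsection hold for all weak solutions. They combine a Povzner-type computation \cite{Pov} with Villani's use of $D$ to control small relative velocities \cite{Vil98}, which was applied to moments in \cite{CCL}.

The points $v,v',v_*,v'_*$ are the vertices of a rectangle with sides $|z|\sin\frac\theta2$ and $|z|\cos\frac\theta2$. Therefore
\begin{equation}\label{rect}
|\Delta\zeta|\leq\theta|z|^2\sup|\nabla^2\zeta|\qquad\text{and}\qquad|\Delta\zeta|\leq\theta|z|\sup|\nabla\zeta|,
\end{equation}
with the suprema taken over the rectangle. The measure $B\,d\sigma\,dv_*\,dv$ is invariant under the exchange of $(v,v_*)$ with $(v',v'_*)$. If a set $\mathcal N$ is defined in terms of $v+v_*$ and $|z|$, then \eqref{hell} and the Cauchy--Schwarz inequality give
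\begin{equation}\label{CS}
\int_{\mathcal N}B\,|ff_*-f'f'_*|\,|\Delta\zeta|\leq2\Big(D(f)\int_{\mathcal N}B\,ff_*\,|\Delta\zeta|^2\Big)^{1/2}.
\end{equation}
In particular, by \eqref{B1}, the integral in \eqref{weak} converges absolutely.

Fix a smooth, concave, nondecreasing function $\chi$ with $\chi(x)=x$ on $[0,\frac12]$ and $\chi=1$ on $[\frac32,\infty)$. For $1\leq R\leq\rho$, $p\geq4$ and $q\geq0$, define
\[
w_q(x)=\chi(x/\rho^2)^{q/2}\,\chi(x/R^2)^{p/2},\qquad\Psi_q(x)=\int_0^xw_q,\qquad E_q(t)=\int f_t\,\Psi_q(|v|^2).
\]
The function $w_q$ is nondecreasing, with $w_q(2x)\leq Cw_q(x)$ and $xw_q'(x)\leq Cw_q(x)$. Hence $cxw_q\leq\Psi_q\leq xw_q$. The function $\zeta(v)=\Psi_q(|v|^2)$ satisfies $|\nabla^2\zeta|\leq Cw_q(|v|^2)$. It may be used in \eqref{weak}, because $\zeta-|v|^2\in C^2_b$ and energy is conserved.

\begin{lemma}\label{lem:povzner}
Fix $q\geq\kappa$ and $p\geq4$. There is a constant $L$ such that, if $L\leq R\leq\rho$, then for almost every $t$,
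\begin{align}
\tfrac d{dt}E_q&\leq-c\rho^{-\kappa}E_{q-\kappa}+C\big(\rho^{-\kappa}+D(f_t)\big)E_q+CR^{-p},\label{up}\\
\tfrac d{dt}E_q&\geq-C\rho^{-\kappa}E_{q-\kappa}-CD(f_t)E_q .\label{down}
\end{align}
\end{lemma}

\begin{proof}
Write $w=w_q$, $\Psi=\Psi_q$, $x=|v|^2$ and $x_*=|v_*|^2$, and put $A=\int f|v|^{2-\kappa}w(|v|^2)$. Comparing weights on $\{|v|\leq\rho\}$ and $\{|v|>\rho\}$ gives
\begin{equation}\label{Acomp}
A\leq C\rho^{-\kappa}E_{q-\kappa},\qquad\rho^{-\kappa}E_{q-\kappa}\leq CA+C\rho^{-\kappa}E_q .
\end{equation}
We split the integral in \eqref{weak} according to the set $\mathcal N=\{2|z|\leq|v+v_*|\}$.

\emph{Collisions in $\mathcal N$.} Here all points of the rectangle have comparable norms, and $|z|\leq2|v|$. Since $\kappa<4$, \eqref{B1} and \eqref{rect} give
\[
\int B|\Delta\zeta|^2d\sigma\leq C|v|^{4-\kappa}w(x)^2\leq C\,|v|^{2-\kappa}w(x)\cdot x_*w(x_*).
\]
By \eqref{CS}, the contribution of $\mathcal N$ is at most $\varepsilon A+C\varepsilon^{-1}D(f)E_q$ in absolute value, for any $\varepsilon>0$.

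\emph{Collisions outside $\mathcal N$.} By the exchange symmetry and the symmetry between the two particles, their contribution is
\begin{equation}\label{outside}
\iint_{\mathcal N^c,\ x_*\leq x}ff_*\Big(\int B\,\overline{\Delta\zeta}\,d\sigma\Big)\,dv_*\,dv .
\end{equation}
Here $\sigma=\cos\theta\,z/|z|+\sin\theta\,n$, and the bar denotes the average over unit vectors $n\perp z$. The identity is first obtained for $\theta$ bounded away from $0$, and the bounds below justify passing to the limit. On this region $|z|\geq\frac23|v|$, so $\int B\theta^2d\sigma\leq C|v|^{-\kappa}$.

A direct computation (see, e.g., \cite{Fou}) gives
\[
|v'|^2=\bar x+Y\sin\theta,\qquad\bar x=x-(x-x_*)\sin^2\tfrac\theta2,\qquad Y=|z|\,v\cdot n .
\]
The variable $Y$ has average zero, and $Y^2\leq xx_*$. Let $\Theta(y)=\Psi(y)+\Psi(x+x_*-y)$, so that $\Delta\zeta=\Theta(|v'|^2)-\Theta(x)$. Taylor's formula at $\bar x$ gives $\overline{\Delta\zeta}=r-\ell$, where
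\[
0\leq r\leq\theta^2xx_*\sup_{[0,2x]}w',\qquad\ell=\int_{\bar x}^x\big[w(y)-w(x+x_*-y)\big]\,dy .
\]
Since $\theta\leq\pi/2$, we have $\bar x\geq(x+x_*)/2$. The integrand in $\ell$ is therefore nonnegative, and $\ell\leq\theta^2xw(x)$. Thus \eqref{outside} is at least $-CA$. With \eqref{Acomp}, this proves \eqref{down}.

For the upper bound, note that $w'(y)\leq Cw(y)/y\leq CR^{-2}w(y)/\chi(y/R^2)$, and that the last expression is nondecreasing in $y$. Hence $r\leq C\theta^2xx_*w(x)/\min\{x,R^2\}$. Since $\int f_*x_*=d$, the contribution of $r$ to \eqref{outside} is at most
\[
C\int f\,\frac{|v|^{2-\kappa}w(|v|^2)}{\min\{|v|,R\}^2}\leq CL^{-2}A+C_LR^{-p}.
\]
On $\{|v|\leq L\}$ we used $w(|v|^2)\leq(|v|/R)^p$ and $p>\kappa$.

To bound $\ell$ from below, take $L^2\geq20d$. Consider the collisions with $x_*\leq2d$, $L^2\leq x\leq\rho^2/2$ and $\pi/4\leq\theta\leq\pi/2$. They satisfy $x_*\leq x/10$ and $\bar x\leq0.9x$, and they lie outside $\mathcal N$. Since $\chi(\cdot/\rho^2)$ is linear on $[0,x]$,
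\[
\ell\geq0.1x\,\big[w(0.9x)-w(0.2x)\big]\geq0.1x\,\big(1-(2/9)^{q/2}\big)\,w(0.9x)\geq cxw(x).
\]
For these collisions $B\geq c|v|^{-\kappa}$, and the set $\{x_*\leq2d\}$ has $f$-mass at least $1/2$. So the contribution of $-\ell$ is at most
\[
-c\int_{L^2\leq|v|^2\leq\rho^2/2}f|v|^{2-\kappa}w(|v|^2)\leq-cA+C\rho^{-\kappa}E_q+C_LR^{-p},
\]
with $c$ independent of $L$. Choose $L$ large and $\varepsilon$ small, add the three contributions, and use \eqref{Acomp}. This proves \eqref{up}.
\end{proof}

Since $\int_0^\infty D(f_t)\,dt\leq H_0$, Gr\"onwall's lemma turns \eqref{up} into
\begin{equation}\label{gron}
E_q(t)+\rho^{-\kappa}\int_s^tE_{q-\kappa}\,d\tau\leq C\big(E_q(s)+\rho^\kappa R^{-p}\big),\qquad0\leq s\leq t\leq\rho^\kappa .
\end{equation}

\begin{lemma}\label{lem:tail}
Fix $N\geq1$ and $0<\eta\leq1/\kappa$. For every weak solution and every $t\geq1$,
\[
\frac1t\int_{t/2}^t\int_{|v|>t^\eta}f_\tau|v|^2\,dv\,d\tau\leq C\,\mathcal I_N(t).
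\]
\end{lemma}

\begin{proof}
Recall that $\mathcal I_N(t)\geq t^{-N}$, so we may assume that $t$ is large. Take $\rho=t^{1/\kappa}$, $R=t^\eta$ and $p=\max\{4,(N+1)/\eta\}$. Then $\rho^\kappa R^{-p}\leq\mathcal I_N(t)$ and $E_{N\kappa}(0)\leq\mathcal I_N(t)$.

Put $s_0=0$. Suppose that $E_{(N-j)\kappa}(s_j)\leq C\mathcal I_N(t)$ for some $j\leq N-2$. By \eqref{gron}, there is $s_{j+1}\in[s_j,s_j+t/(2N)]$ with $E_{(N-j-1)\kappa}(s_{j+1})\leq C\mathcal I_N(t)$. We thus reach a time $s_{N-1}\leq t/2$ with $E_\kappa(s_{N-1})\leq C\mathcal I_N(t)$. A last application of \eqref{gron} gives $\int_{t/2}^tE_0\leq Ct\,\mathcal I_N(t)$. Since $E_0\geq c\int_{|v|>R}f|v|^2$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
Let $\eta=1/(2\kappa+4)$ and $R=t^\eta$, so that $R^{\kappa+2}=\sqrt t$. Choose times $t/2\leq t_0<t_1<\dots<t_{2N}=t$ with gaps at least $t/(8N)$, such that \eqref{Hthm} holds for $s=t_j$ whenever $j<2N$. By dissipativity, $H(f_{t_{j+1}})\leq H(f_\tau)$ for almost every $\tau\in[t_j,t_{j+1}]$. Integrate Theorem \ref{thm:static} over this interval. Using \eqref{Hthm}, Lemma \ref{lem:tail} and $e^{-cR^2}\leq Ct^{-N}$, we get
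\[
\frac t{8N}\,H(f_{t_{j+1}})\leq C\sqrt t\,H(f_{t_j})+Ct\,\mathcal I_N(t).
\]
That is, $H(f_{t_{j+1}})\leq Ct^{-1/2}H(f_{t_j})+C\mathcal I_N(t)$. After $2N$ steps,
\[
H(f_t)\leq Ct^{-N}H_0+C\,\mathcal I_N(t)\leq C\,\mathcal I_N(t).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:lower}}

\begin{proof}
Let $a=\log_2\Lambda_0$. The hypothesis and $\mathcal E(1)\geq1$ give $\mathcal E(r)\geq cr^{-a}$ for $r\geq1$. Summing over dyadic shells then gives
\begin{equation}\label{doubling}
\int f_0|v|^2\min\{1,|v|/r\}^{k}\leq C_k\,\mathcal E(r)\qquad\text{for }k>a,\ r\geq1 .
\end{equation}
The upper bound follows from Theorem \ref{thm:main} with $N\kappa>a$.

For the lower bound, take $p=a+4$ and $R=\rho=(\Lambda t)^{1/\kappa}$, with $\Lambda\geq1$ and $t$ large. By \eqref{gron} and \eqref{doubling}, $E_\kappa(s)\leq C\mathcal E(\rho)$ for all $s\leq t$. Also $E_{2\kappa}(0)\geq c\,\mathcal E(\rho)$. Applying Gr\"onwall's lemma to \eqref{down} with $q=2\kappa$ gives
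\[
E_{2\kappa}(t)\geq(c-C\Lambda^{-1})\,\mathcal E(\rho).
\]
Fix $\Lambda$ so that the bracket is positive. Since $\Psi_{2\kappa}(|v|^2)\leq|v|^2\min\{1,|v|/\rho\}^p$, the Gibbs variational inequality yields
\[
\tfrac14E_{2\kappa}(t)\leq H(f_t)+\log\int M\,e^{\Psi_{2\kappa}(|v|^2)/4}\leq H(f_t)+C\rho^{-p}.
\]
For large $t$ the last term is negligible compared with $\mathcal E(\rho)$. Finally, $\mathcal E(\rho)\geq c\,\mathcal E(t^{1/\kappa})$.
\end{proof}

\section{Extensions}\label{sec:ext}

Conditions \eqref{B1}--\eqref{B2} allow kernels with bounded collision frequency. The bound \eqref{rate} therefore survives the usual construction of weak solutions by approximation \cite{Vil98,CCL}.

\begin{proposition}\label{prop:exist}
For every normalized $f_0$ with $H(f_0)\leq H_0$, there is a weak solution that satisfies \eqref{rate} for every $N$.
\end{proposition}

\begin{proof}
The kernels $B_n=B_-+\min\{B-B_-,n\}$ increase to $B$ and satisfy \eqref{B1}--\eqref{B2} with the same constants. Moreover $\sup_z\int B_n\,d\sigma<\infty$, so the collision operator for $B_n$ is a bounded bilinear map on $L^1(\br v^2dv)$. Hence there is a unique solution $f^n$ in this space, and it is the strong limit of the solutions for the bounded kernels $\min\{B_n,j\}$ as $j\to\infty$. Those solutions are global and conservative, and they obey the $H$ theorem \cite{Ark,Lu}. By lower semicontinuity, $f^n$ satisfies \eqref{Hthm} with $s=0$. By uniqueness, it does so for every $s$. Theorem \ref{thm:main} thus applies to $f^n$, with a constant independent of $n$.

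The densities $f^n_t$ are tight and uniformly integrable. By \eqref{CS}, the functions $t\mapsto\int f^n_t\zeta$ are equicontinuous. So, along a subsequence, $f^n_t\to f_t$ and $f^n_t\otimes f^n_t\to f_t\otimes f_t$ weakly in $L^1$ for every $t$. The energy passes to the limit, by \eqref{gron} with $q=\kappa$, $p=4$ and $R=\rho\to\infty$. The entropy is convex and lower semicontinuous in $f$, and the entropy production for each fixed kernel is convex and lower semicontinuous in $f\otimes f$. With Fatou's lemma and monotone convergence, this gives \eqref{rate}, as well as \eqref{Hthm} with $s=0$.

It remains to check \eqref{weak}. By \eqref{rect} and \eqref{CS}, the region $|z|\leq\varepsilon$ contributes $O(\varepsilon^{2-\kappa/2})$, uniformly in $n$. On $|z|>\varepsilon$, the integral equals $\frac12\iint f^nf^n_*L_n$, where $L_n=\int B_n\overline{\Delta\zeta}\,d\sigma$. The average of $v'-v$ over the azimuth is $-z\sin^2\frac\theta2$, so $|\overline{\Delta\zeta}|\leq C\theta^2|z|^2$. Hence $|L_n|\leq C|z|^{2-\kappa}$, and $L_n$ converges pointwise. Since $|z|^{2-\kappa}$ grows subquadratically and the densities are uniformly integrable, we may let $n\to\infty$ and then $\varepsilon\to0$.
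\end{proof}

Only Lemma \ref{lem:peaks} used the angular singularity, and only the proof of Theorem \ref{thm:main} used dissipativity. Without these two hypotheses we still obtain convergence in time average, as in \cite{CCL}, but now for all data of finite energy. We do not obtain a sharp rate in this case.

\begin{proposition}\label{prop:cutoff}
Assume \eqref{B1}, and assume that $B\geq c_0\br z^{-\kappa}$ for $\pi/4\leq\theta\leq\pi/2$. Then every weak solution satisfies
\[
\frac1t\int_{t/2}^t\int|f_\tau-M|\,\br v^2\,dv\,d\tau\leq C\big(t^{-1/4}+\mathcal I_1(t)\big),\qquad t\geq1,
\]
and the right side tends to zero.
\end{proposition}

\begin{proof}
Lemmas \ref{lem:bulk} and \ref{lem:tail} hold under these hypotheses. We may assume that $t$ is large. Let $R=t^{1/(2\kappa+8)}$. By Lemma \ref{lem:bulk} and the Cauchy--Schwarz inequality,
\[
\int|f_\tau-\widetilde M|\,\br v^2\leq C\Big(t^{1/4}\sqrt{D(f_\tau)}+\int_{|v|>R}f_\tau|v|^2+e^{-cR^2}\Big).
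\]
The same quantity bounds the difference between the mass, momentum and energy of $\widetilde M$ and those of $M$. The parameters of $\widetilde M$ lie in a compact set, so it also bounds $\int|\widetilde M-M|\br v^2$, up to a constant. Now average over $\tau$, using $\int_0^\infty D\leq H_0$ and Lemma \ref{lem:tail}.
\end{proof}

\appendix
\section{Estimates for Gaussians and spheres}

\begin{lemma}\label{lem:korn}
Let $J$ be a bounded matrix field that is the Hessian of a smooth function, and let $\mu$ be a centered isotropic Gaussian measure on $\R^d$. With $\lambda=\frac1d\int\tr J\,d\mu$,
\[
\int|J-\lambda\I|^2\,d\mu\leq9\int|J^\circ|^2\,d\mu .
\]
\end{lemma}

\begin{proof}
By scaling, assume that $\mu$ is standard. Let $\tau=\frac1d\tr J$. Symmetry of third derivatives gives $(d-1)\partial_i\tau=\sum_j\partial_jJ^\circ_{ij}$. For a multi-index $\beta$, let $\mathrm{He}_\beta$ be the Hermite polynomial and put $a_\beta(u)=\int u\,\mathrm{He}_\beta\,d\mu$. Then $\int u^2d\mu=\sum_\beta a_\beta(u)^2/\beta!$. Given $\beta\neq0$, choose $i$ with $\beta_i$ maximal. Testing the identity against $\mathrm{He}_{\beta-e_i}M$ gives
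\[
(d-1)\,a_\beta(\tau)=\sum_ja_{\beta-e_i+e_j}(J^\circ_{ij}).
\]
By the choice of $i$, we have $(\beta-e_i+e_j)!\leq2\beta!$. Moreover, the triple $(i,j,\beta-e_i+e_j)$ determines $\beta$. By the Cauchy--Schwarz inequality,
\[
\int(\tau-\lambda)^2d\mu\leq\frac{2d}{(d-1)^2}\int|J^\circ|^2d\mu .
\]
Since $|J-\lambda\I|^2=|J^\circ|^2+d(\tau-\lambda)^2$ and $2d^2/(d-1)^2\leq8$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:compact}
For every $\varepsilon>0$ there is $k=k(d,\varepsilon)$ such that $\|\Pi(\psi\otimes m)\|\leq\varepsilon\|\psi\|+\|\psi_k\|$ for all $\psi\in L^2(\R^d)$.
\end{lemma}

\begin{proof}
The operator $\Pi$ averages over the action $z\mapsto Oz$ of the orthogonal group, under which $v$ becomes $A_Ov+(\I-A_O)v_*$, with $A_O=\frac12(\I+O)$. Expand $\psi/m$ in Hermite polynomials, and represent the component of degree $j$ isometrically by a symmetric tensor $c_j$. Mehler's formula gives
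\[
\|\Pi(\psi\otimes m)\|^2=\br{\Pi(\psi\otimes m),\psi\otimes m}=\sum_j\br{K_jc_j,c_j},\qquad K_j=\EE\,A_O^{\otimes j},
\]
where $O$ is Haar distributed. Since $\Pi$ is a contraction, it suffices to show that $\|K_j\|_{\mathrm{op}}\to0$.

The operator $K_j$ is symmetric, so for independent $O_1,\dots,O_d$,
\[
\|K_j\|_{\mathrm{op}}^d=\|K_j^d\|_{\mathrm{op}}\leq\EE\,\|A_{O_1}\cdots A_{O_d}\|_{\mathrm{op}}^j .
\]
We have $|A_Ox|\leq|x|$, with equality only if $Ox=x$. So the product has norm $1$ only if $O_1,\dots,O_d$ have a common nonzero fixed vector. A given nonzero vector is almost surely not fixed by $O$. Hence each new $O_i$ almost surely lowers the dimension of the common fixed space, until that space is trivial. Dominated convergence finishes the proof.
\end{proof}

\begin{lemma}\label{lem:sphere}
For $u\in L^2(\Sp)$, with $\theta$ the angle between $\omega$ and $\omega'$,
\[
\operatorname{Var}(u)\leq C_d\iint_{\pi/4\leq\theta\leq\pi/2}|u(\omega)-u(\omega')|^2\,d\omega\,d\omega' .
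\]
\end{lemma}

\begin{proof}
By the Funk--Hecke formula, the quadratic form on the right is diagonal in spherical harmonics. Its eigenvalue in degree $l\geq1$ is a fixed positive multiple of $\int_{\pi/4}^{\pi/2}(1-P_l(\cos\theta))\sin^{d-2}\theta\,d\theta$, where $P_l$ is the zonal polynomial with $P_l(1)=1$. These numbers are positive. They have a positive limit as $l\to\infty$, because a bounded kernel defines a compact operator.
\end{proof}

\end{document}
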